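\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Mg}{\mathcal M_g}
\newcommand{\Tg}{\mathcal T_g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\E}{\mathbb E}
\newcommand{\gr}{\mathsf g}
\newcommand{\hor}{\mathrm{hor}}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A gap for central charges]{A gap for central charges\\ on moduli of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

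\begin{abstract}
We show that moduli spaces of curves of large genus impose on central charges a gap of the kind known for unitary representations of the Virasoro algebra. There is a universal $\varepsilon>0$ such that, for large $g$, every non-constant Teichm\"uller modular form has weight at least $\varepsilon$, whatever the finite-index subgroup and the unitary multiplier system. Below the gap, tensor-valued forms vanish in a range linear in $g$. In particular, no finite \'etale cover of $\Mg$ carries a non-zero holomorphic tensor of degree between $1$ and $\varepsilon g$, and every projective variety of dimension at most $\varepsilon g$ dominated by such a cover is rationally connected.
\end{abstract}

\maketitle

\section*{Introduction}

A vertex operator algebra of central charge $c$ determines a \textit{sheaf of coinvariants} on the moduli space of curves $\Mg$. This is a $\mathscr D$-module twisted by $\Lambda^{c/2}$, where $\Lambda$ is the Hodge line bundle \cite{dgt}. For Heisenberg vertex algebras, where $c$ is a positive integer, Tarasca \cite{ta} has extended these sheaves to the moduli space $\mathcal A_g$ of principally polarized abelian varieties. On $\mathcal A_g$, the integrality of $c$ reflects a property of the space itself. A Siegel modular form of weight $c/2<g/2$ exists only if $c$ is a non-negative integer \cite{re,fr}, and vector-valued forms of small weight obey strong vanishing theorems \cite{we}.

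No Lie group acts transitively on Teichm\"uller space. Its substitute is the infinitesimal action of the Virasoro algebra \cite{adkp,bs}, whose unitary highest weight modules are also constrained: one has $c=0$ or $c\geq\frac12$ \cite{fqs}, and for $c=0$ only the trivial module is unitary \cite{go}. Friedan and Shenker \cite{fs} proposed to define conformal field theories by holomorphic sections of projectively flat Hermitian bundles on $\Mg$. This leads one to ask whether the geometry of $\Mg$ enforces such constraints when no vertex algebra, and no factorization property, is given. We prove that in large genus it enforces both a gap above $c=0$ and triviality at $c=0$.

Let $\Gamma$ be a finite-index subgroup of the mapping class group, acting on the Teichm\"uller space $\Tg$, and let $H$ be a Hilbert space. A \textit{unitary Teichm\"uller modular form of central charge $c\in\mathbb R$} is a holomorphic map $f\colon\Tg\to H$ such that
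\[
f(\gamma X)=\det(C_\gamma\tau_X+D_\gamma)^{c/2}\,u_\gamma f(X)\qquad\mbox{for $\gamma\in\Gamma$.}
\]
Here $\tau_X$ is the period matrix, the determinant is the automorphy factor of $\Lambda$, any branch of its power is chosen, and $u_\gamma$ is a unitary operator. No growth condition is imposed. For instance, the vacuum section of a vector bundle of coinvariants with unitary connection is such a form. See \cite{cc} for the case of holomorphic vertex operator algebras.

\begin{thm}
\label{thm:gap}
There exists $\varepsilon>0$ such that, for $g\geq1/\varepsilon$ and all $\Gamma$ and $H$, a non-zero unitary Teichm\"uller modular form of central charge $c\leq\varepsilon$ is constant and has $c=0$.
\end{thm}

An even theta constant has a holomorphic square root on $\Tg$ \cite{te}. This has $c=\frac12$, so necessarily $\varepsilon<\frac12$.

Next, let $K$ be the relative canonical bundle of the universal curve $\pi$, and let $E_h:=\pi_*K^h$. Thus $E_1$ is the Hodge bundle and $E_2$ is the cotangent bundle. Correlation functions of primary fields of weights $h_1,\dots,h_n$ take values in $E_{h_1}\otimes\cdots\otimes E_{h_n}$. Call an $H$-valued section on $\Tg$ \textit{equivariant} if each $\gamma\in\Gamma$ transforms it by a unitary operator of $H$. Call a line bundle \textit{pseudo-effective} if it has a singular Hermitian metric of semipositive curvature.

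\begin{thm}
\label{thm:van}
For each $h\geq1$ there exists $\varepsilon>0$ with the following property. Let $g\geq1/\varepsilon$, $c\leq\varepsilon$, $n\geq 1$, and let $h_1,\dots,h_n$ be positive integers with
\[
h_1\leq h\qquad\mbox{and}\qquad h_1+\dots+h_n\leq\varepsilon g.
\]
Then, for all $\Gamma$ and $H$ and every pseudo-effective line bundle $L$ on $\Tg/\Gamma$, every equivariant holomorphic section of
\[
\Lambda^{c/2}\otimes L^{-1}\otimes E_{h_1}\otimes\cdots\otimes E_{h_n}\otimes H
\]
on $\Tg$ is zero.
\end{thm}

The case $c=0$ and $H=\mathbb C$ has the following geometric consequences.

\begin{thm}
\label{thm:geo}
There exists $\varepsilon>0$ such that, for $g\geq1/\varepsilon$ and every connected finite \'etale cover $M$ of $\Mg$:
\begin{enumerate}[(i)]
\item The bundles $(\Omega^1_M)^{\otimes m}$ and $E_1^{\otimes m}$ have no non-zero holomorphic section for $1\leq m\leq\varepsilon g$.
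\item A smooth projective variety of dimension at most $\varepsilon g$ which receives a dominant rational map from $M$ is rationally connected.
\end{enumerate}
\end{thm}

The linear order of these ranges is optimal. Indeed, $\Lambda\subset E_1^{\otimes g}$ and $\Lambda^{13}\subset(\Omega^1_M)^{\otimes(3g-3)}$ have sections on level covers, and $\Mg$ is of general type for large~$g$.

The closest results in the literature concern one-forms, which vanish on $\Mg$ for $g\geq5$ and on certain covers \cite{fpt,fnpt}. Part (i) applies to all covers and to all tensors. These include symmetric differentials, which define no cohomology classes. Part (ii) is a birational counterpart of the theorem that $\overline{\mathcal M}_g$ admits no non-trivial fibration \cite{gkm}.

\smallskip

The proofs use Weil--Petersson random surfaces. By work of Mirzakhani \cite{mi}, a surface of large genus looks like the hyperbolic disk from most of its points. One can thus cut out a large disk and glue it back by a diffeomorphism of the circle. We show that this integrated Virasoro action asymptotically preserves the Weil--Petersson measure (Theorem~\ref{thm:volume}).

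Along these surgeries, the curvature of $K$ tends to the $H^{1/2}$ metric of Kirillov and Yuriev \cite{ky} on $\mathrm{Diff}(S^1)/S^1$. This metric has \textit{vanishing geodesic distance}, by a theorem of Bauer, Bruveris, Harms and Michor \cite{bbhm} building on \cite{mm}; see also \cite{bhp}. We deduce that an equivariant map of small degree from the universal curve to a projective space is constant on the fibers (Theorem~\ref{thm:rigid}). Hence correlation functions of small central charge have no poles on the diagonals, while the Ward identities produce such poles.

\smallskip

We do not determine the best $\varepsilon$. It is natural to ask whether the central charges in $(0,1)$ which occur in arbitrarily large genus are exactly those of the discrete series $1-6/(m(m+1))$ from \cite{fqs}. Our argument does not settle this.

\smallskip

The material is arranged in five sections. In \S\ref{sec:backg} we collect facts on curvature forms and random surfaces. In \S\ref{sec:chain} we construct short chains of holomorphic disks of univalent functions. The associated surgeries are studied in \S\ref{sec:surgery} and applied to projective maps in \S\ref{sec:rigid}. Theorems \ref{thm:gap}--\ref{thm:geo} are proven in \S\ref{sec:ward}.

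\section{Background}
\label{sec:backg}

This section fixes the notation and records two estimates.

\subsection{Curvature forms}
\label{sec:curv}
Let $g\geq3$ and $N:=3g-3$. It is enough to prove the theorems after shrinking $\Gamma$, so we take $\Gamma$ torsion-free. Then $M:=\Tg/\Gamma$ is a smooth quasi-projective variety. Let $\cC^n$ be the $n$-th fibered power of the universal curve $\pi\colon\cC\to M$, and let $\widetilde\cC^n$ be its pull-back to $\Tg$.

Put $dd^c:=\frac{i}{2\pi}\partial\db$. For a closed real $(1,1)$-form $\Theta$, a function $\varphi\not\equiv-\infty$ is \textit{$\Theta$-psh} if $\varphi+\vartheta$ is plurisubharmonic for every local potential $\vartheta$ of $\Theta$.

Let $\psi$ be the Chern form of the hyperbolic metric on $K$, and let $\psi_i$ be its pull-back from the $i$-th factor of $\cC^n$. We use the following facts.
\begin{enumerate}[(a)]
\item The form $\psi$ is semipositive and restricts to $dA/2\pi$ on each fiber. The form $\omega:=\pi_*\psi^2$ is a universal positive multiple of the Weil--Petersson form \cite{w86}.
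\item The \textit{horizontal} lift of a tangent vector of $M$ is the lift $\psi$-orthogonal to the fiber. Its $\db$ along the fiber is the harmonic Beltrami differential representing the vector \cite{sch}.
\item The Quillen metric on $\Lambda$ has Chern form $\omega/12$ \cite{zt1}.
\item Projective structures on the fibers of $\pi$ form a holomorphic torsor under $\Omega^1_M$. The Fuchsian structures form a smooth section $R_{\rm hyp}$ of it, and $\db R_{\rm hyp}$ is a non-zero constant multiple of $\omega$ \cite{zt2}.
\end{enumerate}

We give $M$ the Weil--Petersson probability measure. On $\cC^n$, the $n$ points are in addition independent and uniform for the hyperbolic area. Expectations are denoted by $\E$. For a measure, viewed as a generalized function, $\E$ denotes its total mass.

\subsection{Masses of positive currents}
For a positive $(1,1)$-current $T$ on $\cC^n$, let $T_\hor$ be its restriction to horizontal lifts, and let $\tr T_\hor$ be the trace of $T_\hor$ with respect to $\omega$. Let $T_i$ be the ratio of $T$ to $\psi_i$ on the $i$-th vertical direction.

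\begin{lemma}
\label{lem:mass}
Let $\Theta=a\omega+\sum h_i\psi_i$ with $a,h_i\geq0$, let $\varphi$ be $\Theta$-psh on $\cC^n$, and let $T=\Theta+dd^c\varphi$.
\begin{enumerate}[(i)]
\item The average of $\varphi$ over the last point agrees almost everywhere with a $\Theta'$-psh function, where $\Theta'=\bigl(a+\frac{h_n}{2g-2}\bigr)\omega+\sum_{i<n}h_i\psi_i$.
\item One has $\E\,T_i=h_i$ and $\E\tr T_\hor\leq12N\bigl(a+\sum\frac{h_i}{2g-2}\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) states the positivity of the push-forward of $T\wedge\psi_n$. The identity in (ii) is Stokes' theorem on the fibers.

Each $\psi_i$ is the sum of a vertical and a horizontal semipositive form. Hence the push-forward of $T\wedge\psi_1\wedge\dots\wedge\psi_n/(2g-2)^n$ to $M$ dominates the fiberwise average of $T_\hor$. By (i), this reduces the inequality to the case $n=0$. After averaging over the sheets, we may assume that $\varphi$ is defined on $\Mg$.

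By (c), $T$ is then the curvature of a singular metric on the $\mathbb R$-line bundle $\Lambda^{12a}$. A power of $\Lambda$ extends to the normalized Satake closure of the coarse moduli space, whose boundary has codimension at least two. The local weights of the metric extend plurisubharmonically across this boundary \cite{gr}. Pulling back, $T$ extends to a closed positive current of class $12a\lambda$ on $\overline{\mathcal M}_g$.

The form $\omega$ extends to a closed positive current with continuous local potentials, of class $\kappa=12\lambda-\delta$ \cite{w85,w90}. The class $\kappa$ is ample and $\kappa-\lambda=11\lambda-\delta$ is nef \cite{ch}. Therefore
\[
\int_{\Mg}T\wedge\omega^{N-1}\leq12a\,\lambda\cdot\kappa^{N-1}\leq12a\,\kappa^N=12a\int_{\Mg}\omega^N.\qedhere
\]
\end{proof}

\subsection{Random surfaces}
For a hyperbolic surface $X$, let $\Delta=\dv\circ\operatorname{grad}$, let $\lambda_1(X)$ be the first positive eigenvalue of $-\Delta$, and let $\sys(X)$ be the systole. Let $\inj(X,p)$ be the injectivity radius at $p$.

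\begin{theorem}[\cite{mi}; see also \cite{mo}]
\label{thm:random}
There exists $b>0$ such that, for every $R$,
\[
\Prob(\lambda_1(X)>b)\to1\quad\mbox{and}\quad\Prob(\inj(X,p)>R)\to1\qquad\mbox{as $g\to\infty$.}
\]
Moreover, $\limsup_g\Prob(\sys(X)\leq\eta)=O(\eta^2)$ as $\eta\to0$.
\end{theorem}

In the next lemma $X$ is fixed, with area normalized to $1$, and $p,p'$ are independent uniform points. Let $p^+$ be the point at distance $\log3$ from $p$ along a geodesic with uniformly random direction.

\begin{lemma}
\label{lem:expander}
Assume $\lambda_1(X)\geq b>0$.
\begin{enumerate}[(i)]
\item Let $\varphi\in L^1(X)$ satisfy $\Delta\varphi\geq-2h$. Put $\varphi_0:=\E\max(\varphi(p),\varphi(p'))$ and $A:=4h/b$. Then, for $B>2A$,
\[
\|(\varphi-\varphi_0)_+\|_{2}\leq3A\qquad\mbox{and}\qquad\Prob(\varphi<\varphi_0-B)\leq A/(B-2A).
\]
\item For a bounded function $u$ from $X$ to a Hilbert space,
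\[
\E\|u(p)-u(p')\|^2\leq C_b\,\E\|u(p)-u(p^+)\|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the heat flow reduces us to smooth $\varphi$. Let $m$ be a median of $\varphi$. A function $u$ vanishing on half of the area satisfies $b\|u\|_2^2\leq2\|\nabla u\|_2^2$. For $u=(\varphi-m)_+$, one has $\|\nabla u\|_2^2=-\int u\Delta\varphi\leq2h\|u\|_2$, so $\|u\|_2\leq A$. For $u=\min((m-\varphi)_+,t)$, one has
\[
\|\nabla u\|_2^2=\int u\Delta\varphi\leq t\int(\Delta\varphi)_+\leq2ht,
\]
so $\Prob(\varphi\leq m-t)\leq A/t$. It follows that $\varphi_0-m\leq2A$ and that $m-\varphi_0\leq\int_0^\infty\min(1,A/t)^2dt=2A$. This gives (i).

For (ii), averaging over circles of radius $\log3$ multiplies the $\lambda$-eigenspace by a value of the spherical function of the hyperbolic plane. This value is continuous in $\lambda$, is less than $1$ for $\lambda>0$, and tends to $0$ at infinity. It is thus bounded away from $1$ for $\lambda\geq b$.
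\end{proof}

\section{Short chains of univalent functions}
\label{sec:chain}

We recast the vanishing of the $H^{1/2}$ distance as a statement on holomorphic disks.

\subsection{The conformal radius}
Let $D$ be the unit disk and $D_r$ the disk of radius $r$. Let $\cS$ be the set of functions
\[
F(z)=z+b_0+b_1z^{-1}+\cdots
\]
which are univalent and nowhere zero on a neighborhood of $\{|z|\geq1\}$. For $r\leq1$ close to $1$, let $\Omega_F^r\ni0$ be the domain enclosed by $F(\partial D_r)$. Let $G_F\colon D\to\Omega^1_F$ be the Riemann map with $G_F(0)=0$ and $G_F'(0)>0$, and put
\[
k(F):=-2\log G_F'(0).
\]
The following formula goes back to \cite{ky}.

\begin{lemma}
\label{lem:levi}
For a holomorphic family $F_t$ in $\cS$, write the vector field $G_{F_0}^*(\dot F_0\circ F_0^{-1})$ on the unit circle as $\sum_{n\in\mathbb Z}u_nz^{1-n}\partial_z$. Then
\[
\partial_t\partial_{\bar t}\,k(F_t)\big|_{t=0}=2\sum_{n\geq1}n|u_n|^2.
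\]
\end{lemma}

\begin{proof}
Apply to the domains first $G_{F_0}^{-1}$, and then the time $-t$ flow of $\sum_{n\leq0}u_nz^{1-n}\partial_z$. This changes $k$ by a harmonic function of $t$. The new boundaries are parametrized by $z+t\sum_{n\geq1}u_nz^{1-n}+O(t^2)$. The error is holomorphic in $t$, so it does not affect $\partial_t\partial_{\bar t}k$ at $0$, and we drop it.

The enclosed area is then $\pi(1-|t|^2\sum(n-1)|u_n|^2)$. The Riemann map is $\sum g_mz^m=z+\bar t\sum\bar u_nz^{n+1}+O(|t|^2)$, and the area also equals $\pi\sum m|g_m|^2$. Hence $g_1^2=1-2|t|^2\sum n|u_n|^2+O(|t|^3)$.
\end{proof}

\subsection{Chains}
A \textit{chain} is a sequence of complex affine maps $f_1,\dots,f_J$ from a neighborhood of $\overline D$ to $\cS$ such that
\[
f_1(0)=z,\qquad f_j(\tfrac12)=f_{j+1}(0),\qquad f_J(\tfrac12)=z-\tfrac12.
\]
Put $e_j:=\sup_{\overline D}\partial_t\partial_{\bar t}(k\circ f_j)$. The construction below uses the traveling waves of \cite{mm,bbhm}.

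\begin{lemma}
\label{lem:chain}
For every $\delta>0$ there is a chain with $\sum_j\sqrt{e_j}<\delta$.
\end{lemma}

\begin{proof}
Give vector fields on $\mathbb R/2\pi\mathbb Z$ the norm $\|v\|^2=\sum(1+|n|)|\widehat v(n)|^2$. The function
\[
v(x):=\sum_{n=1}^m\frac{\cos nx}{n}\Big/\sum_{n=1}^m\frac1n
\]
has maximum $1$, and $\|v\|\to0$ as $m\to\infty$. The integral $\int_0^{2\pi}dx/(1-\alpha v)$ equals $2\pi$ at $\alpha=0$ and diverges as $\alpha\to1$. Choose $\alpha\in(0,1)$ for which it equals $3\pi$. Along the flow of $\dot x=\alpha v(x-t)$, the quantity $x-t$ decreases by exactly $2\pi$ in time $3\pi$. This flow is thus a path of analytic diffeomorphisms from the identity to the rotation by $\pi$, of length at most $3\pi\|v\|$.

Conjugation by a fixed M\"obius transformation is bounded for this norm. Hence there are analytic paths $(\xi_t)_{0\leq t\leq1}$, with $\int\|\dot\xi_t\circ\xi_t^{-1}\|\,dt$ arbitrarily small, from the identity to the half-turn of $D$ exchanging $0$ and $\frac12$.

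By conformal welding, $\xi_t=G_t^{-1}\circ F_t$ for a unique $F_t\in\cS$, where $G_t$ is $G_{F_t}$ precomposed with a rotation. Explicitly, extend $\xi_t$ to a smooth family of diffeomorphisms of $\overline D$ which are conformal near the circle, and solve the Beltrami equation with their coefficients, extended by zero. This shows that the $F_t$ are univalent on a fixed neighborhood of $\{|z|\geq1\}$ and smooth in $t$. One has $F_0=z$ and $F_1=z-\frac12$.

The fields $\dot\xi_t\circ\xi_t^{-1}$ and $G_t^*(\dot F_t\circ F_t^{-1})$ differ by a holomorphic field on $D$ vanishing at $0$. By Lemma~\ref{lem:levi}, the Levi form of $k$ at $\dot F_t$ is therefore at most $2\|\dot\xi_t\circ\xi_t^{-1}\|^2$. For large $J$, the maps
\[
f_j(t):=F_{(j-1)/J}+2t\,(F_{j/J}-F_{(j-1)/J})
\]
form a chain, and $\limsup_J\sum\sqrt{e_j}\leq2\sqrt2\int\|\dot\xi_t\circ\xi_t^{-1}\|\,dt$.
\end{proof}

\section{Surgeries and the Weil--Petersson measure}
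\label{sec:surgery}

We now let univalent functions act on pointed surfaces, and we show that this action almost preserves volume where the injectivity radius is large. No constant in this section depends on $g$ or $\Gamma$.

\subsection{The unit tangent bundle}
\label{sec:unit}
Let $\cU\to M$ be the bundle of triples $x$ consisting of a surface $X$, a point $p\in X$, and a tangent direction at $p$. It carries the probability measure for which the direction is uniform. A point $x$ determines a covering $D\to X$ taking $0$ to $p$ and the positive real direction to the given one. Let $\Pi\subset\mathrm{PSU}(1,1)$ be its deck group.

A tangent vector $v$ at $x$ is an infinitesimal conjugation of $\Pi$ by a continuous vector field $\dot w$ on $\overline D$, tangent to the circle, such that $\nu=\db\dot w$ is a bounded $\Pi$-invariant Beltrami differential. The boundary values of $\dot w$ depend only on $v$. Put
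\[
\|v\|:=\inf\,(\|\nu\|_\infty+\|\dot w\|_\infty).
\]
Suppose that $\nu$ vanishes on $D_r$, and deform $X$ by $\nu$ while carrying along the point and the direction. This vector is represented by the field with $\dot w(0)=0$ and $\dot w'(0)\in\mathbb R$, and its norm is at most $C_r\|\nu\|_\infty$.

Until the end of \S\ref{sec:jac}, $o(1)$ refers to the limit $\inj(x)\to\infty$. By the compactness of normalized quasiconformal maps of $D$, this condition is preserved by uniformly quasiconformal maps of pointed surfaces. Such maps also change the systole by a bounded factor.

\subsection{The divergence of Virasoro vector fields}
Let $\chi$ be a radial function equal to $0$ near the origin and to $1$ outside some $D_r$. For $n\geq0$ and $a\in\mathbb C$, let $V_n(a)$ be the real vector field on $\cU$ obtained by deforming by the periodization of $\db(\chi az^{1-n})$. This Beltrami differential pairs with a quadratic differential $q=\sum_{k\geq0}q_kz^{k-2}dz^2$ to give $\pi aq_n$, so $V_n(a)$ does not depend on $\chi$. Up to sign, it is the action of the Virasoro generator $aL_{-n}$ in the uniformizing coordinate. For every fixed $\varrho<1$ and large $\inj(x)$, a suitable choice of $\chi$ gives
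\begin{equation}
\label{eq:normV}
\|V_n(a)\|\leq C_\varrho\,\varrho^{-n}|a|.
\end{equation}

\begin{lemma}
\label{lem:div}
Fix $\eta>0$ and $\varrho<1$. On the locus $\sys\geq\eta$, one has $|\dv V_n(a)|\leq o(1)\varrho^{-n}|a|$, uniformly in $n$.
\end{lemma}

\begin{proof}
Define one-forms $\theta_k=\overline{\theta_{-k}}$ on $\cU$ by writing $\dot w=iz\sum_k\theta_k(v)z^{-k}$ on the circle. They satisfy the Maurer--Cartan equation
\begin{equation}
\label{eq:MC}
d\theta_k=\frac i2\sum_{l+m=k}(m-l)\,\theta_l\wedge\theta_m.
\end{equation}
Indeed, near a given point of $\cU$, the boundary conjugacies $w$ belong to a holomorphic motion of small dilatation. Hence they depend analytically on the parameters with values in the H\"older space $C^{2/3}$. In the angular coordinate, $2\pi\theta_k(\partial_s)=\int e^{ikw}\partial_sw\,dw$ as a Young integral, so
\[
2\pi\,d\theta_k(\partial_s,\partial_t)=\int e^{ikw}\left(\partial_tw\,d\partial_sw-\partial_sw\,d\partial_tw\right).
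\]
Expanding in Fourier series gives \eqref{eq:MC}. The sum converges absolutely because $C^{2/3}\subset H^{1/2}$.

For $k\geq0$, consider the Poincar\'e series
\[
P_k:=\sum_{\gamma\in\Pi}\gamma^*(z^{k-2}dz^2)=\Bigl(z^{k-2}+\sum_{n\geq2}e_{kn}z^{n-2}\Bigr)dz^2.
\]
For fixed $r<1$, the disks $\gamma D_r$ with $\gamma\neq1$ are eventually disjoint, and they lie in an annulus which shrinks to the unit circle. Thus the sum over $\gamma\neq1$ tends to zero in $L^1(D_r)$, and
\begin{equation}
\label{eq:e}
|e_{kn}|\leq o(1)\varrho^{-n}\qquad\mbox{uniformly in $k$ and $n$.}
\end{equation}
For $\dot w$ normalized at $0$ as in \S\ref{sec:unit}, Stokes' theorem gives $\theta_k(v)=\frac1{\pi i}\int_X\nu P_k$ for $k\geq1$, and $\theta_0(v)$ is the real part of the same expression. For $k\geq2$ the normalization is irrelevant, and $\theta_k$ is the pull-back of the $(1,0)$-covector $P_k/\pi i$ of $M$.

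On the fibers of $\cU\to M$, the forms $\theta_{-1},\theta_0,\theta_1$ are dual to generators $Z_{-1},Z_0,Z_1$ of the complexified action of $\mathrm{PSU}(1,1)$. This action preserves the measure, which is a constant multiple of $\omega^N\wedge\theta_{-1}\wedge\theta_0\wedge\theta_1$. For $n=0,1$, the field $V_n(a)$ is a constant combination of the $Z_j$, and so has no divergence. For $n\geq2$, write
\[
V_n(a)=Y+\sum_{|j|\leq1}\theta_j(V_n(a))\,Z_j.
\]
The three coefficients are $-iae_{1n}$, its conjugate, and $\mathrm{Re}(-iae_{0n})$. Conjugating $\Pi$ in the direction of $Z$ changes $\sum_{\gamma\neq1}\gamma^*q$ at the rate
\[
\sum_{\gamma\neq1}\gamma^*(L_Zq)-L_Z\sum_{\gamma\neq1}\gamma^*q,
\]
where $L_Z$ is the Lie derivative. Hence $Z_je_{0n}$ and $Z_je_{1n}$ also satisfy \eqref{eq:e}. This bounds the divergence of the vertical part.

It remains to treat $Y$. Unfolding the Weil--Petersson product gives
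\begin{equation}
\label{eq:pet}
\langle q,P_k\rangle=C_0\,q_k/(k^3-k)\qquad\mbox{for $q\in H^0(X,K^2)$ and $k\geq2$,}
\end{equation}
with $C_0$ universal. Therefore $\iota_Y\omega=(n^3-n)\,\mathrm{Re}(C_1\bar a\theta_n)$ with $C_1$ universal. For $|j|\leq1$, the coefficient of $\theta_j$ in $L_Y\theta_j=\iota_Yd\theta_j$ is a multiple of $\theta_0(Y)=0$, by \eqref{eq:MC}. So $\dv Y$ is the $\omega$-trace of $d\iota_Y\omega$ on the common kernel of $\theta_{-1},\theta_0,\theta_1$. Only terms of type $(1,1)$ contribute to this trace, and \eqref{eq:MC} gives
\begin{equation}
\label{eq:divY}
|\dv Y|\leq Cn^3|a|\sum_{k\geq2}(2k+n)\,|\langle P_{n+k},P_k\rangle|.
\end{equation}
For fixed $k$, the product $\langle P_{n+k},P_k\rangle$ is $o(1)$ uniformly in $n$, by \eqref{eq:e} and \eqref{eq:pet}.

To bound the tail, let $\{q^i\}$ be an orthonormal basis of $H^0(X,K^2)$. The mean value inequality on balls of radius $\eta/2$ gives $\sum_i|q^i(z)|^2\leq C_\eta(1-|z|)^{-4}$. Parseval's identity on the circle $|z|=1-1/m$ then gives $\sum_{k\leq2m}\sum_i|q^i_k|^2\leq C_\eta m^4$. By \eqref{eq:pet}, one has $\|P_k\|^2\leq Ck^{-6}\sum_i|q^i_k|^2$. Summing over dyadic intervals,
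\[
\sum_{k\geq m}k\|P_k\|^2\leq C_\eta/m.
\]
By the Cauchy--Schwarz inequality, the terms with $k\geq m$ in the sum in \eqref{eq:divY} total at most $C_\eta n/m$. As $m$ is arbitrary, $|\dv Y|\leq o(1)n^4|a|$.
\end{proof}

\subsection{Surgeries}
\label{sec:surg}
Fix a chain, and let $\cK:=\bigcup_jf_j(\overline D)\subset\cS$. In the rest of this section, constants may depend on $\cK$, and all estimates are uniform in $F\in\cK$. Choose $r_0<1$ such that every $F\in\cK$ is univalent and nowhere zero near $\{|z|\geq r_0\}$. Then choose $\varrho_1<\varrho_2<1$ and $r_1\in(r_0,1)$ such that
\begin{equation}
\label{eq:annulus}
G_F(\{\varrho_1\leq|z|\leq\varrho_2\})\subset F(\{r_0<|z|<r_1\})\qquad\mbox{for all $F\in\cK$.}
\end{equation}

For $r\in(r_0,1)$ and large $\inj(x)$, the disk $D_r$ embeds in $X$. Define
\[
X^F:=\left(X\setminus\overline D_{r_0}\right)\cup_F\Omega_F^r.
\]
This surface does not depend on $r$, inherits a marking from $X$, and varies holomorphically with $F$. Together with the point $0\in\Omega^r_F$ and the positive real direction, it defines a point $S_F(x)\in\cU$. For $F=z$ this is $x$. For $F=z-\frac12$ it is the same marked surface, with $p$ moved by the distance $\log3$ in the given direction.

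Let $\zeta_{x,F}\colon\Omega^r_F\to D$ be the lift of the inclusion $\Omega_F^r\subset X^F$ which fixes $0$, with respect to the covering determined by $S_F(x)$.

\begin{lemma}
\label{lem:chart}
Fix $r\in(r_0,1)$. Uniformly on $\Omega^r_F$, one has $\zeta_{x,F}=G_F^{-1}+o(1)$, and the derivative of $x\mapsto\zeta_{x,F}$ along $v$ is $o(1)\|v\|$.
\end{lemma}

\begin{proof}
Extend $F$ from $\{r_0\leq|z|\leq1\}$ to a diffeomorphism $\widehat F\colon D\to\Omega^1_F$ which is the identity near $0$. By compactness, this can be done with uniform bounds. Let $\mu$ be the Beltrami coefficient of $\widehat F$. Let $w_x$ be the quasiconformal self-map of $D$ with coefficient $\sum_\gamma\gamma^*\mu$, normalized by $w_x(0)=0$ and $w_x'(0)>0$. Then $\zeta_{x,F}=w_x\circ\widehat F^{-1}$. The maps $w_x\circ\widehat F^{-1}\circ G_F$ are normalized, uniformly quasiconformal, and conformal on disks exhausting $D$. Hence they tend to the identity, which is the first claim.

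For the second claim we complexify the deformation. Let $\|v\|\leq1$. Extend a representative $\nu$ by reflection, solve the Beltrami equation for $s\nu$, and compose with a one-parameter group of M\"obius maps. This gives quasiconformal maps of the sphere which are holomorphic in $s$ and uniformly close to the identity for small $s$. They conjugate each $\gamma\in\Pi$ to a M\"obius map $\gamma_s$, and for real $s$ they define a path $x_s$ with velocity $v$.

Let $B:=D_r\cup\{|z|>1/r\}\cup\{\infty\}$. There is a fixed $s_0>0$ such that the sets $\gamma_sB$ are disjoint for $|s|<s_0$ and large $\inj(x)$. The maps $\gamma_s\gamma^{-1}$ on $\gamma B$ then form a holomorphic motion of $\Pi B$. It extends to a holomorphic motion $m_s$ of the sphere \cite{sl}, whose Beltrami coefficient is holomorphic in $s$ and bounded by $|s|/s_0$ \cite{br}.

Extend $\mu$ to $\Pi B$ by reflection and periodicity. Let $W_s$ fix $0,1,\infty$ and have coefficient $\mu$ on $\Pi B$ and the coefficient of $m_s$ elsewhere. For $|s|<s_0/2$, these maps are holomorphic in $s$, uniformly quasiconformal, and conformal on fixed neighborhoods of $0$ and $\infty$. For real $s$, uniqueness for the Beltrami equation gives $W_s\circ m_s^{-1}=\alpha(s)w_{x_s}$ with $\alpha(s)\in\mathbb C^\times$, where $w_{x_s}$ is extended by reflection. This symmetry gives
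\[
\alpha(s)^2=W_s'(0)\lim_{z\to\infty}W_s(z)/z.
\]
So $\alpha$ extends holomorphically, and $|\alpha|$ is bounded above and below.

For $z\in D_r$, the function $s\mapsto w_{x_s}(z)=W_s(z)/\alpha(s)$ thus has a uniformly bounded holomorphic extension to $|s|<s_0/2$. By the first claim, it tends to a constant on the real axis. By Vitali's theorem, its derivative at $0$ tends to zero.
\end{proof}

\subsection{The Jacobian}
\label{sec:jac}

\begin{theorem}
\label{thm:volume}
Fix $\eta>0$. For large $R$, each map $S_F$ with $F\in\cK$ is an open embedding of $\{\inj>R,\ \sys>\eta\}$ into $\cU$. Its Jacobian tends to $1$ as $R\to\infty$, uniformly in $x$, $F$, $g$ and $\Gamma$.
\end{theorem}

\begin{proof}
First we invert the surgery. Let $y\in\cU$ have large injectivity radius, and let $\zeta$ be a holomorphic map close to $G_F^{-1}$ on $\Omega_F^{r_2}$, for a fixed $r_2\in(r_1,1)$. Define $I(y,\zeta)\in\cU$ by removing the closure of $\zeta(\Omega_F^{r_0})$ and gluing in $D_{r_1}$ via $\zeta\circ F$. It is uniformly quasiconformally equivalent to $y$, and
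\begin{equation}
\label{eq:inverse}
x=I(S_F(x),\zeta_{x,F}).
\end{equation}
We claim that
\begin{equation}
\label{eq:dI}
\|dI(v,\dot\zeta)\|\leq C\bigl(\|v\|+\|\dot\zeta\|_\infty\bigr).
\end{equation}
Represent $v$ by $\dot w$, and let $\chi$ be a cut-off function supported in $\zeta(\Omega_F^{r_1})$ and equal to $1$ near the closure of $\zeta(\Omega_F^{r_0})$. The Beltrami differential
\[
\nu-\db\bigl(\chi\,(\dot w-\dot\zeta\circ\zeta^{-1})\bigr)
\]
describes the same variation of the surface, in a trivialization in which $\zeta$ is constant where $\chi=1$. It vanishes there, so it also describes the variation of $I$. Its sup norm is bounded by the right-hand side of \eqref{eq:dI}, and the claim follows from \S\ref{sec:unit}.

By \eqref{eq:inverse}, \eqref{eq:dI} and Lemma~\ref{lem:chart}, one has $\|v\|\leq C\|dS_F(v)\|+o(1)\|v\|$. Hence $dS_F$ has a uniformly bounded inverse.

Suppose now that $S_F(x)=S_F(x')=y$, and put $\ell:=\|\zeta_{x,F}-\zeta_{x',F}\|_\infty$. Applying $I(y,\cdot)$ to the segment between these two maps gives a path from $x$ to $x'$ of length at most $C\ell$, along which the injectivity radius is large. Lemma~\ref{lem:chart} gives $\ell\leq o(1)\ell$. So $\ell=0$ and $x=x'$.

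Finally, join $z$ to $F$ by a piecewise affine path $F_t$ in $\cK$ of bounded length. The velocity of $S_{F_t}$ is a vector field $Y_t$ on its image. It is the infinitesimal regluing by $\dot F_t\circ F_t^{-1}$. On the annulus $\varrho_1\leq|z|\leq\varrho_2$ from \eqref{eq:annulus}, expand
\[
(\zeta_{x,F_t})_*(\dot F_t\circ F_t^{-1})=\sum_{n\in\mathbb Z}a_nz^{1-n}\partial_z.
\]
The terms with $n<0$ act trivially on $\cU$, so $Y_t=\sum_{n\geq0}V_n(a_n)$. Regard the $a_n$ as functions of $S_{F_t}(x)$. Lemma~\ref{lem:chart}, the bound on $dS_{F_t}^{-1}$, and Cauchy's estimates give
\[
|a_n|\leq C\varrho_1^n\qquad\mbox{and}\qquad\|da_n\|\leq o(1)\varrho_1^n.
\]
Apply \eqref{eq:normV} and Lemma~\ref{lem:div} with $\varrho=\varrho_2$, noting that the systole is at least $\eta/C$ on the image. This gives $|\dv Y_t|\leq o(1)\sum_n(\varrho_1/\varrho_2)^n$. The logarithm of the Jacobian is $\int\dv Y_t\,dt$, and the statement follows.
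\end{proof}

\subsection{Further marked points}
\label{sec:spect}
Consider a sequence of triples $(g,\Gamma,n)$ with $g\to\infty$ and $n/g\to0$. From now on, $o(1)$ refers to this limit. Let $\cU^{(n)}:=\cU\times_M\cC^n$, with additional points $q=(q_1,\dots,q_n)$. When these lie outside $D_{r_1}$, they are also points of $X^F$. This extends $S_F$ to an open subset of $\cU^{(n)}$.

Let $\gr^\beta_X$ be the Green function of $\beta-\Delta$ on $X$. It is the periodization of the Green function of the disk, and $\int\gr_X^\beta(p,q)\,dA(q)=1/\beta$. For $\beta=2$, the Green function of the disk is comparable to $e^{-2d}$ at large distance~$d$.

\begin{lemma}
\label{lem:good}
There exist $b'>0$ and open sets $\cG\subset\cU^{(n)}$ of probability $1-o(1)$ such that, for all $F\in\cK$:
\begin{enumerate}[(i)]
\item $S_F\colon\cG\to\cU^{(n)}$ is an open embedding with Jacobian $1+o(1)$, uniformly.
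\item On $S_F(\cG)$, one has $\lambda_1(X)\geq b'$ and $\sum_i\gr_X^2(p,q_i)\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $X\setminus D_{r_1}$, let $e^u$ be the ratio of the area forms of $X^F$ and $X$. Then $\Delta u=2(e^u-1)$, and $u$ is bounded on $\partial D_{r_1}$ by Lemma~\ref{lem:chart}. By the maximum principle, $|u|\leq C$. Together with Lemma~\ref{lem:chart}, this shows that $X$ and $X^F$ are uniformly bi-Lipschitz. Their first eigenvalues are therefore comparable.

Let $\beta:=2e^{-C}$. Both $|u|$ and $\gr^2_{X^F}(0,\cdot)$ are subsolutions of $\Delta-\beta$ on $X\setminus D_{r_1}$, and both are bounded on $\partial D_{r_1}$. Since $\gr^\beta_X(p,\cdot)$ is bounded below on $D_{r_1}$, the maximum principle gives
\begin{equation}
\label{eq:comparison}
|u|+\gr^2_{X^F}(0,\cdot)\leq C'\gr^\beta_X(p,\cdot)\qquad\mbox{on $X\setminus D_{r_1}$.}
\end{equation}

For small $\eta$, choose $R(\eta)$ such that the Jacobians in Theorem~\ref{thm:volume} are within $\eta$ of $1$. Define $\cG$ by
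\[
\lambda_1(X)>b,\qquad\sys(X)>\eta,\qquad\inj(X,p)>R(\eta),\qquad\sum_i\gr^\beta_X(p,q_i)<\eta.
\]
The last condition keeps the $q_i$ outside $D_{r_1}$, and it fails with probability $O(n/\eta g)$. By Theorem~\ref{thm:random}, $\Prob(\cG)\to1$ if $\eta\to0$ slowly enough. The Jacobian on $\cU^{(n)}$ is the Jacobian on $\cU$ times $\exp\sum u(q_i)$. Both statements now follow from \eqref{eq:comparison}.
\end{proof}

Let $f$ be one of the disks of the chain. For $x\in\cG$, the points $S_{f(t)}(x)$ define a holomorphic disk
\[
f_x\colon\overline D\to\cC^{n+1},\qquad t\mapsto(X^{f(t)},0,q).
\]
The next lemma bounds the mass on these disks of a current which does not involve the point $p$.

\begin{lemma}
\label{lem:base}
Let $T$ be a current on $\cC^n$ as in Lemma~\ref{lem:mass}, pulled back to $\cC^{n+1}$ by forgetting $p$. Then, as measures on $D$,
\[
\E\left[1_\cG\,f_x^*T\right]\leq C\Bigl(a+\frac1g\sum h_i\Bigr)\,i\,dt\wedge d\bar t.
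\]
\end{lemma}

\begin{proof}
Let $(X,p,q)$ now denote $f_x(t)$. The velocity of $f_x$ is given by a bounded Beltrami differential $\mu$ supported in $D_{\varrho_2}$, with the $q_i$ carried along. Let $\nu$ be its harmonic projection, and let $w$ be the vector field on $X$ with $\db w=\mu-\nu$. By \S\ref{sec:curv}(b), the velocity in $\cC^n$ is the horizontal lift of $\nu$ plus vertical components of lengths $|w(q_i)|$. We claim that
\begin{equation}
\label{eq:w}
|w|\leq C\gr^2_X(p,\cdot).
\end{equation}

On $D$, choose $\nu_0=(1-|z|^2)^2\overline{\phi(z)}$ with $\phi$ holomorphic such that $\mu-\nu_0$ has zero integral against every $z^k$ with $k\geq0$. The Taylor coefficients of $\phi$ are $O(k^3\varrho_2^k)$. The Cauchy transform $w_0$ of $\mu-\nu_0$ is bounded and continuous, and it vanishes outside $D$. Near the circle and inside it,
\[
w_0(z)=-\int_{1/z}^{\bar z}(1-z\tau)^2\,\overline{\phi(\bar\tau)}\,d\tau=O\bigl((1-|z|)^3\bigr),
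\]
since the difference of $w_0$ and this integral expression is holomorphic and vanishes on the circle. So $w_0$ has hyperbolic length $O(e^{-2d})$ at distance $d$ from $0$. The periodizations of $\nu_0$ and $w_0$ are $\nu$ and $w$, and \eqref{eq:w} follows.

For $z\in X$, let $\epsilon_z\in T_XM$ be the evaluation of quadratic differentials on a unit vector at $z$. Up to phases, $\nu$ is the integral of $\mu(z)\epsilon_z$. Also $\int_XT_\hor(\epsilon_z)\,dA(z)$ is a universal multiple of $\tr T_\hor$, by the definition of the Weil--Petersson metric. By the Cauchy--Schwarz inequality, \eqref{eq:w} and Lemma~\ref{lem:good}(ii), the value of $T$ on the velocity is at most a constant times
\[
Q(X,p,q):=\int_{d(p,z)\leq C}T_\hor(\epsilon_z)\,dA(z)+\sum_i\gr^2_X(p,q_i)\,T_i.
\]
As $T$ does not depend on $p$, the average of $Q$ over $p$ is at most $C(\tr T_\hor+\sum T_i)/g$. Lemmas \ref{lem:good}(i) and \ref{lem:mass}(ii) now give the bound.

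For singular $T$, these inequalities are read as inequalities of measures. The pull-backs are defined because $(x,t)\mapsto(S_{f(t)}(x),t)$ is an open embedding. They disintegrate into the measures $f_x^*T$ by Fubini's theorem applied to a local potential of $T$.
\end{proof}

\section{Rigidity of projective maps}
\label{sec:rigid}

We combine the two previous sections to show that maps of small degree are almost constant along the universal curve. A symmetry argument then shows that they are exactly constant.

\subsection{Maps of bounded type}
\label{sec:type}
Write the points of $\cC^{n+1}$ as $(X,p,q)$, and give $p$ the index $0$. Let $\Phi$ be a meromorphic map from $\widetilde\cC^{n+1}$ to the projective space $\mathbf P(H)$, transformed by each $\gamma\in\Gamma$ through a unitary operator. Let
\[
\Theta=a\omega+h_0\psi_0+\dots+h_n\psi_n\qquad\mbox{with $a,h_i\geq0$.}
\]
We say that $\Phi$ has \textit{type} $(a;h_0,\dots,h_n)$ if there is a function $\varphi$ on $\cC^{n+1}$ such that locally
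\begin{equation}
\label{eq:type}
\varphi+\vartheta=\log\|s\|^2+\upsilon.
\end{equation}
Here $\vartheta$ is a potential of $\Theta$, the function $s\not\equiv0$ is a holomorphic lift of $\Phi$ to $H$, and $\upsilon\not\equiv-\infty$ is plurisubharmonic. The condition persists when $a$ or any $h_i$ is increased.

For unit vectors $e,e'$, put $d([e],[e'])^2:=1-|\langle e,e'\rangle|^2$. Up to a factor $\sqrt2$, this is the Hilbert--Schmidt distance between the two orthogonal projections. Distances between values of $\Phi$ are invariant under the diagonal action of $\Gamma$.

\subsection{Almost constancy}

\begin{theorem}
\label{thm:almost}
Fix $h>0$. Consider a sequence of maps $\Phi$ of types $(a;h,h_1,\dots,h_n)$ such that
\[
g\to\infty,\qquad a\to0,\qquad(n+h_1+\dots+h_n)/g\to0.
\]
Then $\E\,d\bigl(\Phi(X,p,q),\Phi(X,p',q)\bigr)\to0$, where $p$ and $p'$ are independent.
\end{theorem}

\begin{proof}
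Fix $\delta>0$ and a chain as in Lemma~\ref{lem:chain}, and let $\cG$ and $b'$ be as in Lemma~\ref{lem:good}.

First we separate from $\varphi$ a part independent of $p$. Let $\varphi_0(X,q)$ be the average of $\max(\varphi(X,p,q),\varphi(X,p',q))$ over $p$ and $p'$. By Lemma~\ref{lem:mass}(i), after a change on a null set it is $\Theta_0$-psh, where
\[
\Theta_0:=\Bigl(a+\frac h{g-1}\Bigr)\omega+\sum_{i\geq1}h_i\psi_i.
\]
Fix a large constant $B$, and define $\Psi\geq-B$ by
\[
\varphi_0+\Psi=\max(\varphi,\varphi_0-B).
\]
This maximum is $(\Theta_0+h\psi_0)$-psh. As a function of $p$, one has $\Delta\varphi\geq-2h$. By Lemma~\ref{lem:expander}(i), on the locus $\lambda_1\geq b'$ the function $\Psi$ is bounded in $L^2$ along the sequence, and the event $\varphi<\varphi_0-B$ has probability $O(1/B)$.

Let $f=f_j$ and $t_0\in\{0,\frac12\}$. Let $m$ be the harmonic measure on the unit circle seen from $t_0$, and put $[u]:=\int u\,dm-u(t_0)$. For almost every $x\in\cG$, both $\varphi$ and $\varphi_0$ are finite at $f_x(t_0)$. The coordinate of $\Omega^r_{f(t)}$ gives a holomorphic frame of $K$ at the marked point. Hence $f_x^*\psi_0=dd^ck_x$, where
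\[
k_x(t):=2\log\zeta'_{x,f(t)}(0)=k(f(t))+o(1)
\]
by Lemma~\ref{lem:chart}. Let $\vartheta_0$ be a potential of $f_x^*\Theta_0$. The function
\[
u_x:=(\vartheta_0+\varphi_0\circ f_x)+hk_x+\Psi\circ f_x
\]
is subharmonic near $\overline D$. We estimate the contributions of its three terms to $\E(1_\cG[u_x])$.

For the first term, the bracket is the integral of the Green function of $D$ against $f_x^*(\Theta_0+dd^c\varphi_0)$. Its expectation is $o(1)$ by Lemma~\ref{lem:base}. The second term contributes at most $he_j+o(1)$. For the third, let $\rho_F$ be the density of the push-forward by $S_F$ of the measure on $\cG$. By Lemma~\ref{lem:good}, $\rho_F$ is supported on $\lambda_1\geq b'$ and tends to $1$ in $L^2$, uniformly in $F$. Hence
\[
\E\bigl(1_\cG(\Psi\circ S_F-\Psi\circ S_{F'})\bigr)=\E\bigl((\rho_F-\rho_{F'})\Psi\bigr)=o(1)
\]
uniformly in $F,F'\in\cK$. Altogether,
\begin{equation}
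\label{eq:upper}
\E(1_\cG[u_x])\leq he_j+o(1).
\end{equation}

Next we bound $[u_x]$ from below. Lift $f_x$ to $\widetilde\cC^{n+1}$, and let $\Phi_x:=\Phi\circ f_x$. Let $s$ be a nowhere vanishing holomorphic lift of $\Phi_x$ near $\overline D$. By \eqref{eq:type},
\[
\vartheta_0+hk_x+\varphi\circ f_x=\log\|s\|^2+\upsilon
\]
with $\upsilon$ subharmonic. With $e:=s(t_0)/\|s(t_0)\|$, the subharmonic function $\log|\langle s,e\rangle|^2+\upsilon$ is at most $u_x-d(\Phi_x,\Phi_x(t_0))^2$. It equals $u_x$ at $t_0$ if $\varphi\geq\varphi_0-B$ at $f_x(t_0)$. In that case
\[
\int d\bigl(\Phi_x,\Phi_x(t_0)\bigr)^2dm\leq[u_x].
\]
The opposite case has probability $O(1/B)$, and there we use $d\leq1$ and $[u_x]\geq0$. Take the upper limit in \eqref{eq:upper}, and then let $B\to\infty$. This gives
\[
\limsup\,\E\Bigl(1_\cG\int d\bigl(\Phi_x,\Phi_x(t_0)\bigr)^2dm\Bigr)\leq he_j.
\]

For both values of $t_0$, the measure $m$ dominates one third of the uniform measure on the circle. The triangle inequality therefore gives
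\[
\limsup\,\E\bigl(1_\cG\,d(\Phi_x(0),\Phi_x(\tfrac12))\bigr)\leq2\sqrt{3he_j}.
\]
We sum this over $j$. By \S\ref{sec:surg}, the lifted disks form a chain from $(X,p,q)$ to $(X,p^+,q)$, with the same marking at both ends. Thus
\[
\limsup\,\E\,d\bigl(\Phi(X,p,q),\Phi(X,p^+,q)\bigr)\leq2\sqrt{3h}\,\delta.
\]
Since $\delta$ is arbitrary, the limit is zero. Lemma~\ref{lem:expander}(ii), applied to the orthogonal projection onto $\Phi$, and Theorem~\ref{thm:random} complete the proof.
\end{proof}

\subsection{Constancy}

\begin{theorem}
\label{thm:rigid}
For each $h>0$ there exists $\varepsilon>0$ such that every map $\Phi$ of type $(a;h,h_1,\dots,h_n)$ with
\[
g\geq1/\varepsilon,\qquad a\leq\varepsilon,\qquad n+h_1+\dots+h_n\leq\varepsilon g
\]
is independent of $p$.
\end{theorem}

\begin{proof}
Otherwise, there is a sequence as in Theorem~\ref{thm:almost} in which every $\Phi$ depends on $p$. Let $P$ be the orthogonal projection of $H^{\otimes3}$ onto the isotypic component of the two-dimensional irreducible representation of $\mathfrak S_3$. For $\mathbf p=(p_1,p_2,p_3)$, define
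\[
\Xi(X,\mathbf p,q):=\bigl[P\bigl(s(p_1,q)\otimes s(p_2,q)\otimes s(p_3,q)\bigr)\bigr].
\]
For independent vectors $e,e'$, the tensor $e\otimes e\otimes e'$ is not symmetric and has no alternating part, so $P$ does not annihilate it. Hence the expression above is not identically zero, and $\Xi$ is a meromorphic map. It has type $(3a;h,h,h,3h_1,\dots,3h_n)$. Indeed, \eqref{eq:type} holds for the function
\[
\sum_{i=1}^3\varphi(X,p_i,q)+\log\|P(e_1\otimes e_2\otimes e_3)\|^2,
\]
where $e_i$ is a unit vector spanning $\Phi(X,p_i,q)$.

Apply Theorem~\ref{thm:almost} to each of the three variables in turn. For independent triples $\mathbf p,\mathbf p'$, we obtain $\E\,d(\Xi(\mathbf p),\Xi(\mathbf p'))\to0$. For a transposition $\tau$, the pair $(\tau\mathbf p,\mathbf p')$ has the same law as $(\mathbf p,\mathbf p')$, and $\Xi(\tau\mathbf p)=\tau\,\Xi(\mathbf p)$. Therefore
\[
\E\,d(\tau\,\Xi,\Xi)\to0.
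\]
On the other hand, the three transpositions sum to zero on the image of $P$. For a unit vector $e$ in this image, the three numbers $\langle\tau e,e\rangle\in[-1,1]$ sum to zero, so one of them has absolute value at most $\frac12$. Thus $\sum_\tau d(\tau\,\Xi,\Xi)^2\geq\frac34$ wherever $\Xi$ is defined. This is a contradiction.
\end{proof}

\section{Correlation functions of small central charge}
\label{sec:ward}

In this last section we deduce the theorems of the introduction from Theorem~\ref{thm:rigid}.

\subsection{Absence of poles}
Let $\Delta_{ij}\subset\widetilde\cC^n$ be the diagonals, and let $K_i$ be the pull-back of $K$ from the $i$-th factor. A \textit{correlator of central charge $c$} is an equivariant holomorphic section $s$ of
\[
\Lambda^{c/2}\otimes L^{-1}\otimes K_1^{h_1}\otimes\dots\otimes K_n^{h_n}\Bigl(\sum_{i<j}m_{ij}\Delta_{ij}\Bigr)\otimes H
\]
on $\widetilde\cC^n$. Here $L$ is a pseudo-effective line bundle on $M$, the weights $h_i$ are positive integers, and the $m_{ij}=m_{ji}$ are non-negative integers. The \textit{size} of $s$ at the $i$-th point is $d_i:=h_i+\sum_{j\neq i}m_{ij}$.

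\begin{lemma}
\label{lem:type}
For a non-zero correlator $s$, the map $[s]$ has type $(\max(c,0)/24;d_1,\dots,d_n)$.
\end{lemma}

\begin{proof}
Evaluation of one-forms at the $i$-th point is a holomorphic section $\mathrm{ev}_i$ of $E_1^\vee\otimes K_i$. The section $\mathrm{ev}_i\wedge\mathrm{ev}_j$ is non-zero and vanishes along $\Delta_{ij}$. The Hodge metric on $E_1^\vee$ is Griffiths seminegative. Hence, in local holomorphic frames of $K_i$ and $K_j$, the function $\log\|\mathrm{ev}_i\wedge\mathrm{ev}_j/(z_i-z_j)\|^2$ is plurisubharmonic, where $z_i-z_j$ is a local equation of $\Delta_{ij}$.

Using the Quillen, hyperbolic and Hodge metrics and the given metric on $L$, put
\[
\varphi:=\log\|s\|^2+\sum_{i<j}m_{ij}\log\|\mathrm{ev}_i\wedge\mathrm{ev}_j\|^2.
\]
This function is $\Gamma$-invariant. By \S\ref{sec:curv}(c), it satisfies \eqref{eq:type} with the holomorphic lift $s\prod(z_i-z_j)^{m_{ij}}$.
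\end{proof}

\begin{theorem}
\label{thm:nopoles}
For each $d$ there exists $\varepsilon>0$ such that a correlator with $g\geq1/\varepsilon$, $c\leq\varepsilon$, $d_1\leq d$ and $\sum d_i\leq\varepsilon g$ has no pole along any $\Delta_{1j}$.
\end{theorem}

\begin{proof}
Assume $s\neq0$, and write $s(p,q)$ with $q=(q_2,\dots,q_n)$. The pair
\[
\bigl(s(p,q)\otimes s(p',q'),\ s(p,q')\otimes s(p',q)\bigr)
\]
is a correlator in $2n$ points, of central charge $2c$, with values in $(H\otimes H)^{\oplus2}$. Its size at each point is at most twice the corresponding size of $s$. By Lemma~\ref{lem:type} and Theorem~\ref{thm:rigid}, its projective class is independent of $p$. Hence so is the ratio $\|s(p,q)\|/\|s(p,q')\|$. For general $(X,q,q')$, the denominator stays bounded as $p\to q_j$. Therefore so does the numerator.
\end{proof}

\subsection{Ward identities}
Let $y\in X$, with a local coordinate $z$ centered at $y$. The \textit{Schiffer variation} $D_y$ is the derivative at $t=0$ of the family obtained by regluing a disk at $y$ via $z\mapsto z+t/z$. Points distinct from $y$, and coordinates at these points, are carried along.

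The cotangent space to the moduli space of curves with distinct points $p_i$ and non-zero tangent vectors is $H^0(X,K^2(2\sum p_i))$. Up to non-zero constants, $D_y$ is the evaluation at $y$, and the rescaling of the $i$-th tangent vector is the coefficient of the double pole at $p_i$. The two proofs below use the resulting poles, which are those of the usual Ward identities for the stress tensor.

\begin{proof}[Proof of Theorem \ref{thm:van}]
Suppose that $s$ is a non-zero section. It is a correlator $s(p,q)$ with no poles. Choose a local frame of $\Lambda^{c/2}\otimes L^{-1}$. Then $A:=s(p,q)$ and $B:=s(p',q)$ are $H$-valued holomorphic functions on the space of tuples $(X,p,p',q)$ with non-zero tangent vectors at all the points. Put
\[
\sigma(p,p',q,y):=D_yA\otimes B-A\otimes D_yB.
\]
A change of frame multiplies $A$ and $B$ by one scalar function, and $\sigma$ by its square. Also, $\sigma$ is holomorphic wherever $y$ differs from the other points, whether or not these coincide with each other.

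When the other points are distinct, $\sigma$ is the quadratic differential in $y$ given by the covector $dA\otimes B-A\otimes dB$. Thus it has at most double poles. Its leading coefficient at $y=p$ is a non-zero multiple of $h_1A\otimes B$, since $A$ is homogeneous of degree $h_1$ in the tangent vector at $p$, and $B$ does not depend on this vector.

Hence $\sigma$ is a correlator of central charge $2c$, with line bundle $L^2$, which has a pole along $y=p$. Its size at $p$ is at most $h+2$. Its total size is $2\sum h_i+2+4(n+1)\leq12\sum h_i$. For small $\varepsilon$, this contradicts Theorem~\ref{thm:nopoles}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
If $c=0$, then $df$ is an equivariant section of $E_2\otimes H$, and it vanishes by Theorem~\ref{thm:van}. Assume now that $c\neq0$ and $f\neq0$.

The section $df\otimes f-f\otimes df$ of $\Lambda^c\otimes E_2\otimes H^{\otimes2}$ is equivariant, so it vanishes by Theorem~\ref{thm:van}. Thus $f$ takes values in a line, and we may assume that $H=\mathbb C$. By \S\ref{sec:curv}(c) and (d), there is a constant $\alpha$ such that
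\[
R:=R_{\rm hyp}+\alpha\,\partial\log\|f\|^2
\]
is holomorphic away from the zeros of $f$. It is a $\Gamma$-invariant meromorphic family of projective structures, and $fR$ is holomorphic in local coordinates.

Let $R(p)$ be the corresponding projective connection in a coordinate at $p$. A change of this coordinate is constant along a Schiffer variation at $y\neq p$, so its Schwarzian derivative is annihilated by $D_y$. Hence
\[
\sigma(p,y):=f^2\,D_yR(p)
\]
is an equivariant section of $\Lambda^c\otimes K_1^2\otimes K_2^2$, holomorphic off the diagonal.

Near $y$, the function $w=z+t/z$ is a regular coordinate on the deformed curve. Where $f\neq0$, the deformed projective connection in the coordinate $z$ is therefore $\widetilde R_t(w)(w')^2+\{w,z\}$, with $\widetilde R_t$ regular. Its derivative at $t=0$ is $-6z^{-4}+O(z^{-2})$. So $\sigma$ is a correlator of central charge $2c$ and sizes $(6,6)$, with a pole along the diagonal. For small $\varepsilon$, this contradicts Theorem~\ref{thm:nopoles}.
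\end{proof}

\subsection{Tensors and rational maps}

\begin{proof}[Proof of Theorem \ref{thm:geo}]
Part (i) is Theorem~\ref{thm:van} with $c=0$, $H=\mathbb C$, $L$ trivial, and all $h_i$ equal to $2$ or all equal to $1$.

For (ii), suppose that the target is not rationally connected. A smooth projective model $Z$ of its maximal rationally connected quotient has dimension $m$ with $1\leq m\leq\varepsilon g$, and it is not uniruled \cite{ghs}. Hence $K_Z$ is pseudo-effective \cite{bdpp}.

The dominant map $M\dashrightarrow Z$ is a morphism outside a subset of codimension at least two. The pull-back of $K_Z$, its singular metric, and its map to $\Omega^m_M$ all extend across this subset. We obtain a pseudo-effective line bundle $L$ on $M$ with a non-zero map $L\to\Omega^m_M\subset E_2^{\otimes m}$. This contradicts Theorem~\ref{thm:van}.
\end{proof}

\end{document}
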